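\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{The Enumeration of Finite Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost all semigroups of order $n$ have cube zero (are $3$-nilpotent), whether they are counted as multiplication tables or up to isomorphism. For tables this was asserted by Kleitman, Rothschild and Spencer in 1976, with an incomplete proof. It follows that the number $f(n)$ of isomorphism classes is asymptotic to $\frac{1}{n!}\sum_t\binom{n}{t}t^{(n-t)^2+1}$. We also count the exceptions: asymptotically, $nf(n-1)$ classes do not have cube zero, $2f(n-1)\log n$ are not nilpotent, and $f(n-1)$ are monoids. The corresponding results hold for commutative semigroups, and we deduce that almost all finite semirings have cube zero.
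\end{abstract}

\section{Introduction}

Write $f(n)$ for the number of isomorphism classes of semigroups of order~$n$. How large is $f(n)$, and what does a typical finite semigroup look like?

Experience with groups and rings suggests that most associative structures are associative for a trivial reason. Higman~\cite{Higman} and Sims~\cite{Sims} showed that there are $p^{\frac{2}{27}n^3+O(n^{8/3})}$ groups of order $p^n$, the lower bound coming from groups of class two. Blackburn and McLean~\cite{BM}, repairing an argument of Kruse and Price~\cite{KP}, showed that there are $p^{\frac{4}{27}n^3+O(n^{5/2})}$ rings of order $p^n$. Here the lower bound comes from rings of cube zero, and Blackburn and McLean raise the possibility that almost all rings of order $p^n$ are nilpotent. Very recently, Su and Xia~\cite{SX} and Li and Qiao~\cite{LQ} have shown that almost all finite groups have class two, and Li and Qiao have announced that almost all rings of order $p^n$ have cube zero. This paper settles the question when the associative law is the only axiom.

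A semigroup $S$ is \emph{nilpotent} if $|S^k|=1$ for some $k$, and has \emph{cube zero} if $|S^3|=1$. Examples are easy to write down. Partition $[n]=\{1,\ldots,n\}$ into sets $A$ and $Z$, choose $o\in Z$, and choose any function $M\colon A\times A\to Z$. Set $ab=M(a,b)$ for $a,b\in A$, and let every other product be $o$. We call $(A,Z,o,M)$ a \emph{frame} on $[n]$. The number of frames is
\[
h(n)=\sum_{t=1}^n\binom{n}{t}t^{(n-t)^2+1}.
\]

In 1976, Kleitman, Rothschild and Spencer~\cite{KRS} asserted that almost all associative multiplication tables on $[n]$ arise in this way. Their paper gives an outline rather than a full proof. The assertion, together with its version for isomorphism classes, is treated as a conjecture in later work; see~\cite{SYT,DM,DFM}. Semigroups of cube zero have been counted exactly by Distler and Mitchell~\cite{DM}, and they account for more than $99.99\%$ of the semigroups of order $10$~\cite{DJKK}. What has been missing is an upper bound for all the others.

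We prove both versions of the conjecture (Theorem~\ref{main}). In particular,
\[
f(n)\sim h(n)/n!,
\]
and the proportion of semigroups that do not have cube zero is
\[
\exp\bigl(-2n(\log n-\log\log n)+O(n)\bigr).
\]
In fact we find the number of exceptions asymptotically (Theorem~\ref{exceptions}): there are $(1+o(1))\,nf(n-1)$ isomorphism classes that do not have cube zero, and $(2+o(1))f(n-1)\log n$ that are not nilpotent. We also enumerate monoids (Theorem~\ref{monoids}). Koubek and R\"odl~\cite{KR} had treated monoids on the basis of the assertion in~\cite{KRS}.

The upper bound has three steps:
\begin{enumerate}
\item Fix a minimal generating set. Usually only $O(n/\log n)$ elements are not generators, and a set $X$ of $O(n/\log n)$ generators controls all products that involve them.
\item Use associativity to confine each remaining product to a set on which every element of $X$ acts either as a constant or as the identity. The action of $X$ on the largest such set costs almost nothing to record. If that set misses $e$ non-generators, then we have roughly as many choices as for a semigroup of cube zero and order $n-e$.
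\item When $e\leq 1$, determine the multiplication table exactly.
\end{enumerate}
The first step is not new. A minimal generating set is also the starting point of~\cite{KRS}, and the use of a small set of generators to control the rest of the structure is Sims's idea, as applied to rings in~\cite[Section~2]{BM}. The second step is the key to the proof: it bounds the logarithm of the count, which is about $n^2\log n$, with an error of only $O((e+1)n)$. Our arguments are elementary, and use no results from the papers cited.

Section~\ref{sec:cube} counts semigroups of cube zero. Section~\ref{sec:tables} contains the first two steps above, and Section~\ref{sec:general} contains the third. In Section~\ref{sec:comm} we treat commutative semigroups. We then return to structures with two operations, and prove the analogue for semirings of the statement suggested by Blackburn and McLean (Theorem~\ref{semirings}).

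\section{Finite semigroups of cube zero}
\label{sec:cube}

Throughout, $n$ is sufficiently large, logarithms are natural, and
\[
\ell=\log n,\qquad \lambda=\ell-\log\ell,\qquad F(n)=\max_{1\leq t\leq n}(n-t)^2\log t,
\]
the maximum being over integers. Implied constants are absolute, and $\delta$ denotes a positive absolute constant, not always the same one.

A \emph{semigroup on $[n]$} is an associative multiplication table. The \emph{weight} of a set $\mathcal{C}$ of such tables is $\sum_{S\in\mathcal{C}}|\Aut S|$. This is at least $|\mathcal{C}|$, and if $\mathcal{C}$ is closed under isomorphism it equals $n!$ times the number of isomorphism classes in $\mathcal{C}$. So an upper bound on weight serves for both methods of counting.

Call an integer \emph{moderate} if it lies between $n/(20\ell)$ and $20n/\ell$.

\begin{Lem}\label{calculus}
\textup{(i)} If $t=\theta n/\ell$ is moderate, then
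\[
(n-t)^2\log t=n^2(\lambda+\log\theta-2\theta+o(1)).
\]
\textup{(ii)} If $0\leq m\leq n$ and $m$ is not moderate, then
\[
(n-m)^2\log(m+2)+2m\ell\min(2m,n-m)\leq F(n)-n^2.
\]
\textup{(iii)} $F(n)=n^2(\lambda-1-\log 2+o(1))$, and $F(n)-F(n-1)=2n\lambda+O(n)$.
\end{Lem}
\begin{proof}
Part (i) follows by expanding $(1-\theta/\ell)^2(\lambda+\log\theta)$. The function $\log\theta-2\theta$ has a unique maximum, at $\theta=\frac12$, so $F(n)\geq n^2(\lambda-1-\log2+o(1))$.

For (ii), write $m=\beta n$ and $m+2=\theta n/\ell$, and let the left-hand side be $\Sigma n^2$. If $m<n/(20\ell)$, then $\Sigma\leq\lambda-\log 20+o(1)$, and $\log 20>2+\log 2$. If $20n/\ell<m\leq n/5$, then $\log(m+2)\geq0.9\ell$, $(1-\beta)^2\leq1-1.8\beta$ and $4\beta^2\leq0.8\beta$. Hence
\[
\Sigma\leq\log(m+2)-0.8\beta\ell=\lambda+\log\theta-0.8\theta+o(1)\leq\lambda-10.
\]
If $m>n/5$, then $\Sigma\leq(1-\beta^2)\ell+o(1)\leq0.97\ell$. This proves (ii).

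So the maximum defining $F(n)$ is attained at a moderate $t$, and the first formula in (iii) follows from (i). If $t'$ attains the maximum for $n-1$, then
\[
(2n-2t'-1)\log t'\leq F(n)-F(n-1)\leq(2n-2t-1)\log t.
\]
Both bounds are $2n\lambda+O(n)$.
\end{proof}

Clearly $F(n)\leq\log h(n)\leq F(n)+O(n)$. The lemma also shows that, for each fixed $\varepsilon>0$, the proportion of frames with $\bigl|2\ell|Z|/n-1\bigr|>\varepsilon$ is exponentially small in $n^2$. So, averaging over all frames on $[n]$,
\begin{equation}\label{averages}
\operatorname{mean}|A|\sim n\qquad\text{and}\qquad\operatorname{mean}\bigl(|A|/|Z|\bigr)\sim2\ell.
\end{equation}

A \emph{symmetry} of a function $M\colon A\times A\to Z$ is a pair $(\sigma,\tau)$ of permutations of $A$ and $Z$ such that $M(\sigma a,\sigma b)=\tau M(a,b)$ for all $a,b\in A$. The next lemma is a standard orbit count.

\begin{Lem}\label{rigid}
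Let $|A|=r$ and $|Z|=t$, where $n/2\leq r\leq n$ and $n/(40\ell)\leq t\leq40n/\ell$. The number of functions $M\colon A\times A\to Z$ that are not onto, and the number of pairs consisting of a function and a non-trivial symmetry of it, are both at most $t^{r^2}\exp(-\delta n\ell)$.
\end{Lem}
\begin{proof}
The first number is at most $t^{r^2+1}\exp(-r^2/t)$, and $r^2/t\geq n\ell/160$. There are $t!=\exp(O(n))$ choices for $\tau$. If $\sigma=1$ and $\tau\neq1$, then $M$ is not onto. There are at most $n^i$ permutations $\sigma$ that move exactly $i\geq2$ points. Each moves at least $ir$ elements of $A\times A$, and so has at most $r^2-ir/2$ orbits there. Since $M$ is determined by $\sigma$, $\tau$ and one value on each orbit, these permutations contribute at most $t!\sum_{i\geq2}n^it^{r^2-ir/2}$ pairs.
\end{proof}

\begin{Thm}\label{cube}
The number of semigroups of cube zero on $[n]$, and their weight, are both $h(n)\bigl(1+O(\exp(-\delta n\ell))\bigr)$.
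\end{Thm}
\begin{proof}
A semigroup $S$ of cube zero arises from exactly one frame in which the image of $M$ contains $Z\setminus\{o\}$, namely the frame with $Z=S^2$. An automorphism of $S$ is then a symmetry of $M$. By Lemma~\ref{calculus}(ii), the frames in which $|Z|$ is not moderate contribute at most $\exp(F(n)-n^2+O(n\ell))$, even when each is counted $n!$ times. Lemma~\ref{rigid} applies to the rest.
\end{proof}

\section{Counting multiplication tables}
\label{sec:tables}

We call a set of semigroups on $[n]$ \emph{negligible} if its weight is at most $\exp(F(n-1)-\delta n\ell)$. Such a weight is $o(h(n-1))$. By Lemma~\ref{calculus}(iii), any set of at most $\exp(F(n)-\delta n^2)$ tables is negligible.

For each semigroup $S$ on $[n]$, fix a generating set $G$ that is minimal under inclusion. Call its elements \emph{generators}, and put $P=S\setminus G$ and $m=|P|$. Write $\langle Y\rangle$ for the subsemigroup generated by $Y$. By minimality,
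\begin{equation}\label{minimal}
\langle Y\rangle\subseteq P\cup Y\quad\text{for every }Y\subseteq G.
\end{equation}
A \emph{cell} is a pair $(a,b)\in G\times G$, its \emph{entry} is $ab$, and a \emph{line} is a row or a column of $G\times G$. By~\eqref{minimal}, the entry of $(a,b)$ lies in $P\cup\{a,b\}$.

\begin{Lem}\label{small}
There is a set $X_0\subseteq G$ with $|X_0|\leq2m$ and $P\subseteq\langle X_0\rangle$. If $X_0\subseteq X\subseteq G$, then the products with a factor in $X$ determine all products with a factor in $P\cup X$.
\end{Lem}
\begin{proof}
Using a shortest word in the generators, write each $z\in P$ as $sg$, where $g\in G$ and $s$ is represented by a shorter word than $z$. Put $g$ into $X_0$, and put $s$ into $X_0$ if $s\in G$. Induction on length gives $P\subseteq\langle X_0\rangle$.

Left and right multiplication by the elements of $X$ determine an expression for each element of $P$ as a word in $X$. By associativity, they determine left and right multiplication by that element.
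\end{proof}

\begin{Lem}\label{notmoderate}
The semigroups for which $m$ is not moderate form a negligible set.
\end{Lem}
\begin{proof}
Choose $G$ and $X_0$, in at most $3^n$ ways. Choose the entries of all cells, in at most $(m+2)^{(n-m)^2}$ ways. Choose the products $xz$ and $zx$ with $x\in X_0$ and $z\in P$, in at most $n^{2m|X_0|}$ ways. The table is now determined, by Lemma~\ref{small}. Since $|X_0|\leq\min(2m,n-m)$, Lemma~\ref{calculus}(ii) completes the proof.
\end{proof}

From now on $m$ is moderate. For $Y\subseteq S$, say that a set $T\subseteq S$ is \emph{$Y$-uniform} if, for every $y\in Y$, each of the maps $s\mapsto sy$ and $s\mapsto ys$ either is constant on $T$ or fixes every element of $T$. We write \emph{uniform} for $S$-uniform.

We need two simple facts. First, a $G$-uniform set $T$ is uniform: if right multiplication by $y$ is constant on $T$ then so is right multiplication by $yy'$, and if $y$ fixes $T$ then $yy'$ acts on $T$ as $y'$ does. The same applies on the left. Secondly, the action of $y$ on a $Y$-uniform set is determined by its action on any two elements. Hence
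\begin{equation}\label{union}
\text{two $Y$-uniform sets that share two elements have a $Y$-uniform union.}
\end{equation}

\begin{Lem}\label{chooseX}
There is a set $X$, with $X_0\subseteq X\subseteq G$ and $|X|=3m$, for which one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] Every $X$-uniform subset of $P$ has at most $\frac12m+1$ elements.
\item[\textup{(ii)}] There is a uniform set $Z\subseteq P$, with $|Z|>\frac12m+1$, that is maximal among the $X$-uniform subsets of $P$.
\end{enumerate}
\end{Lem}
\begin{proof}
Start with $X=X_0$. If (i) fails then, by~\eqref{union}, there is a unique maximal $X$-uniform set $Z\subseteq P$ with more than $\frac12m+1$ elements. If $Z$ is not uniform, add to $X$ a generator that witnesses this. Then either (i) holds or $Z$ becomes smaller. After at most $m$ additions, (i) or (ii) holds. Neither is affected by enlarging $X$, so we may arrange that $|X|=3m$.
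\end{proof}

Fix such a set $X$, and put $G'=G\setminus X$.

\begin{Lem}\label{confine}
For all $a,b\in G'$, the products with a factor in $X$ determine an $X$-uniform set $C(a,b)$ that contains $ab$.
\end{Lem}
\begin{proof}
Let $C(a,b)$ consist of those $s\in S$ such that, for every $x\in X$,
\[
sx=\begin{cases}s&\text{if }bx=b,\\ a(bx)&\text{otherwise,}\end{cases}
\qquad
xs=\begin{cases}s&\text{if }xa=a,\\ (xa)b&\text{otherwise.}\end{cases}
\]
This set is $X$-uniform, and it contains $ab$ by associativity. If $bx\neq b$, then $bx\in P\cup X$ by~\eqref{minimal}, so $a(bx)$ is determined by Lemma~\ref{small}. The same applies to $(xa)b$.
\end{proof}

\begin{Lem}\label{nonstandard}
The semigroups that satisfy Lemma~\textup{\ref{chooseX}(i)} form a negligible set.
\end{Lem}
\begin{proof}
Choose $G$, $X$ and the products $xz$ and $zx$ with $x\in X$ and $z\in P$, in at most $3^nn^{6m^2}=\exp(o(n^2))$ ways. Next choose the entries of the cells with a coordinate in $X$, in at most $m+2$ ways each. By Lemma~\ref{confine}, each of the remaining $|G'|^2\geq n^2/4$ cells has at most $\frac12m+3\leq\frac23(m+2)$ possible entries. Since $(n-m)^2\log(m+2)\leq F(n)+O(n\ell)$, there are at most $\exp(F(n)-\delta n^2)$ tables.
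\end{proof}

Call $S$ \emph{standard} if $m$ is moderate and Lemma~\ref{chooseX}(ii) holds. In this case put
\[
t=|Z|,\qquad e=m-t.
\]
Then $e+3\leq t$, $|X|\leq6t$ and $n/(40\ell)\leq t\leq20n/\ell$. Say that a set of cells is \emph{dull} if it lies in a single line and at most one element of $Z$ occurs among its entries.

\begin{Thm}\label{count}
\textup{(i)} The standard semigroups with a given value of $e$ have weight at most $\exp\bigl(F(n-e)+O((e+1)n)\bigr)$.

\textup{(ii)} Let $e\leq1$. Those in which a union of at most $21$ dull sets contains at least $k$ cells have weight at most $\exp\bigl(F(n-e)-k\lambda+O(n)\bigr)$.
\end{Thm}
\begin{proof}
The \emph{signature} of $a\in G'$ is the list of products $ax$ and $xa$ for $x\in X$, with each product that equals $a$ replaced by a symbol $*$. Call $a$ a \emph{repeat} if some smaller element of $G'$ has the same signature, and let $j$ be the number of repeats. We may fix $m$ and $j$.

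An automorphism that fixes $X$ pointwise also fixes $P$ pointwise, so it permutes $G'$ and preserves signatures. At most $n^j$ permutations of $G'$ preserve signatures. Hence
\begin{equation}\label{aut}
|\Aut S|\leq n^{|X|+j}=\exp(O(n)+j\ell).
\end{equation}

We build the table in four stages.

\emph{Stage 1.} Choose $G$, $X$, $Z$ and the set of repeats. For each repeat, choose the least element of $G'$ with the same signature. There are at most $5^nn^j$ choices.

\emph{Stage 2.} Choose the products $xz$ and $zx$ with $x\in X$ and $z\in P$. As $Z$ is uniform, there are at most $n+1$ possible actions of $x$ on each side of $Z$. So the number of choices is at most
\[
(n+1)^{2|X|}n^{2|X|e}=\exp\bigl(O((e+1)n)\bigr).
\]

\emph{Stage 3.} Choose the entries of the cells with a coordinate in $X$. We skip the $2j|X|$ cells whose other coordinate is a repeat, since their entries are determined by the rest. Each cell has at most $m+2=t+e+2$ possible entries. Allowing this many, rather than $t$, costs a total factor of at most
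\[
\bigl(1+(e+2)/t\bigr)^{2n|X|}\leq\exp(12(e+2)n).
\]

\emph{Stage 4.} All products with a factor in $P\cup X$ are now known, and it remains to choose $ab$ for $a,b\in G'$. By~\eqref{union}, there is a largest $X$-uniform set $T\subseteq S$ containing $Z$. This set is now known, and $T\cap P=Z$ by the maximality of $Z$. If left or right multiplication by $x\in X$ is constant on $T$, then its value lies in $\langle X\rangle$, and so outside $G'$. Therefore all elements of $T\cap G'$ have the same signature, and $|T\cap G'|\leq j+1$.

If $C(a,b)$ contains two elements of $Z$, then $C(a,b)\subseteq T$, and so $ab$ lies in $Z\cup(T\cap\{a,b\})$. Otherwise $ab$ lies in the known set $(C(a,b)\cap P)\cup\{a,b\}$, which has at most $e+3\leq t$ elements. So each cell has at most $t$ possible entries, apart from at most $2n(j+1)$ cells that have at most $t+2$. These exceptions cost a factor of at most
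\[
(1+2/t)^{2n(j+1)}=\exp\bigl(O((j+1)\ell)\bigr).
\]

Combining the four stages with~\eqref{aut}, the logarithm of the weight is at most
\begin{equation}\label{total}
(n-m)^2\log t+O((e+1)n)-j\bigl(2|X|\log t-O(\ell)\bigr).
\end{equation}
The first term is $(n-e-t)^2\log t\leq F(n-e)$. Since $2|X|\log t\geq n/4$, the last term is at most $0$. This proves (i).

For (ii), we may assume that $k\leq21n$. In Stage~1, also choose the dull sets and, for each of them, an element $v\in Z$ such that no other element of $Z$ occurs among its entries. There are $\exp(O(n))$ choices. The entry of a cell $(a,b)$ in this dull set lies in $\{a,b,v\}\cup(P\setminus Z)$, which has at most four elements. Each line contains at most $j+|X|$ skipped cells. So at least $k-21(j+|X|)$ of the factors in Stages~3 and~4, each at least $t$, may be replaced by $4$. Now $\log t=\lambda+O(1)$ and $|X|\ell=O(n)$, so this lowers~\eqref{total} by at least $k\lambda-O(n)-O(j\ell)$. The term $O(j\ell)$ is absorbed as before.
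\end{proof}

\section{Finite semigroups in general}
\label{sec:general}

By Lemma~\ref{calculus}(iii), $F(n-e)\leq F(n-1)-(e-1)n\ell$ for $1\leq e\leq20n/\ell$. So Theorem~\ref{count}(i) shows that the standard semigroups with $e\geq2$ form a negligible set. We therefore consider a standard semigroup $S$ with $e\leq1$.

Call a line \emph{rich} if all its dull subsets have fewer than $n/10$ cells. Let $A$ be the set of generators whose row and column are both rich, and put $R=G\setminus A$. If $e=1$ and $R\neq\emptyset$, then Theorem~\ref{count}(ii) applies with $k=n/10$. If $e=0$ and $|R|\geq21$, it applies with $k=2.05n$, since distinct lines share at most one cell. As $F(n)=F(n-1)+2n\lambda+O(n)$, both sets of semigroups are negligible. So we assume that
\begin{equation}\label{assume}
\text{either $e=1$ and $R=\emptyset$, or $e=0$ and $|R|\leq20$.}
\end{equation}
Then $|A|=n-o(n)$. The definition of richness gives the following property, which we use repeatedly:
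\begin{equation}\label{rich}
\text{for all $a,c\in A$ and $v\in S$, there is $b\in A$ with $ab,\,bc\in Z\setminus\{v\}$.}
\end{equation}
Below, the word `dually' refers to reversing the order of multiplication.

\begin{Lem}\label{constant}
We have $AA\subseteq P$. There are elements $w,w'\in P$ such that $AZ=ZA=\{w\}$ and $Aw=wA=\{w'\}$.
\end{Lem}
\begin{proof}
Let $a,c\in A$. Suppose that $aZ=\{v\}$ and that right multiplication by $c$ fixes $Z$. With $b$ as in~\eqref{rich}, we get $ab=(ab)c=a(bc)=v$, a contradiction. The dual situation is also impossible. So the left and right actions of the elements of $A$ on $Z$ are all trivial or all constant.

If they are all trivial, choose $b,c\in A$ with $bc\in Z$, and then $a\in A$ with $ab\in Z\setminus\{bc\}$. We get $ab=(ab)c=a(bc)=bc$, a contradiction. So they are all constant. The equation $(ab)c=a(bc)$, with $b$ as in~\eqref{rich}, shows that they have a common value $w$.

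If $ab=b$ with $a,b\in A$, then $bc=a(bc)=w$ whenever $bc\in Z$, contrary to~\eqref{rich}. Dually $ab\neq a$, and so $AA\subseteq P$.

Given $a,c\in A$, choose $b,d\in A$ with $ab,dc\in Z$. Then
\[
wc=((ab)d)c=a(b(dc))=aw.
\]
So $Aw=wA=\{w'\}$ for some $w'$. Moreover $w'c=(aw)c=a(wc)=aw'$, so $w'A$ is also a single element. By~\eqref{rich}, neither $w$ nor $w'$ lies in $A$. Both lie in $\langle A\rangle$, and so both lie in $P$ by~\eqref{minimal}.
\end{proof}

\begin{Lem}\label{oddgenerator}
Suppose that $e=0$, and write $o=w$ and $N=A\cup Z$. Then $ZZ=\{o\}$, and each $y\in R$ has one of the following properties:
\begin{enumerate}
\item[\textup{(a)}] $yZ=Zy=\{o\}$ and $y^2\in Z$;
\item[\textup{(b)}] $y$ is an identity element for $N\cup\{y\}$;
\item[\textup{(c)}] each of the sets $yN$, $Ny$ and $\{y^2\}$ is $\{o\}$ or $\{y\}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Here $P=Z$. For $z\in Z$ and $a,b\in A$ we have $(ab)z=a(bz)=o$. Since $AA$ contains two elements of the uniform set $Z$, it follows that $Zz=\{o\}$.

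Let $y\in R$. By~\eqref{minimal}, $y^2\in Z\cup\{y\}$, and $yb,by\in Z\cup\{y,b\}$ for $b\in A$.

Suppose first that left multiplication by $y$ fixes $Z$. Given $b\in A$, choose $c\in A$ with $bc\in Z\setminus\{o\}$. Then $(yb)c=bc\neq o$, so $yb\notin Z$. If $yb=y$, then $y=yb^2=b^2\in Z$, which is false. So $yb=b$ for all $b\in A$. Given $a\in A$, choose $b\in A$ with $ab\in Z\setminus\{o\}$. Then $(ay)b=ab$, so $ay\notin Z\cup\{y\}$, and hence $ay=a$. Thus right multiplication by $y$ fixes $AA$, and so fixes $Z$. Finally $y^2b=b$, so $y^2\notin Z$ and $y^2=y$. Hence (b) holds. Dually, (b) holds if right multiplication by $y$ fixes $Z$.

We may now suppose that $yZ=\{v\}$ and $Zy=\{v'\}$. Given $b\in A$, choose $c\in A$ with $bc\in Z\setminus\{v\}$. Then $(yb)c=v$, so $yb\neq b$. If $yb\in Z$, then $v=o$. If $yb=y$, then $v=yb^2=y$. So either $v=o$ and $yA\subseteq Z$, or $v=y$ and $yA=\{y\}$. The dual statement holds for $v'$.

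Assume that (a) fails, so that $y^2=y$ or $y\in\{v,v'\}$. If $v=o$, then $y=y^2$ or $y=oy$. In these two cases $yb=y(yb)=o$ and $yb=o(yb)=o$ respectively, for all $b\in A$. So $yN=\{v\}$ whatever the value of $v$, and dually $Ny=\{v'\}$. If $y^2\neq y$, then $y^2\in Z$, and $y=yo$ or $y=oy$. This gives $y^2=o$. Hence (c) holds.
\end{proof}

\begin{Thm}\label{structure}
Apart from a negligible set, every semigroup $S$ on $[n]$ that does not have cube zero has trivial automorphism group and has the following form. There is an element $u$, and a frame $(A,Z,o,M)$ on $[n]\setminus\{u\}$ with $n/(40\ell)\leq|Z|\leq20n/\ell$, such that one of the following holds.
\begin{enumerate}
\item[\textup{(I)}] The set $N=A\cup Z$ is a subsemigroup, with the multiplication defined by the frame. Either $u$ is an identity element, or each of $uN$, $Nu$ and $\{u^2\}$ is $\{o\}$ or $\{u\}$.
\item[\textup{(II)}] The set $A$ generates $S$, and $ab=M(a,b)$ for $a,b\in A$. Also $ZA=\{u\}$ and $uA=\{o\}$.
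\item[\textup{(III)}] The set $A$ generates $S$, and $ZA=\{o\}$. There are a non-empty set $B\subseteq A$ and an element $v\in(Z\cup\{u\})\setminus\{o\}$ such that $BB=\{u\}$, $uB=\{v\}$, and $ua=o$ for $a\in A\setminus B$. We have $M(a,b)=o$ when $a,b\in B$, and $ab=M(a,b)$ for all other $a,b\in A$.
\end{enumerate}
\end{Thm}
\begin{proof}
We may assume that $S$ is standard and satisfies~\eqref{assume}.

Suppose that $e=0$. If every $y\in R$ has property (a) of Lemma~\ref{oddgenerator}, then every generator has this property. An equation $ab=b$ between generators would then give $b=a^2b=o$, which is false, and dually $ab\neq a$. So $GG\subseteq Z$, and $S$ has cube zero. Hence some $u\in R$ has property (b) or (c). The cells $(u,b)$ with $b\in A$ form a dull set, and so do the cells $(b,u)$. If $R$ has a second element, we obtain three dull sets containing at least $2|A|+n/10\geq2.05n$ cells, and such semigroups are negligible by Theorem~\ref{count}(ii). If $R=\{u\}$, then (I) holds.

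Now suppose that $e=1$, so that $A=G$ and $P=Z\cup\{u\}$ for some $u$. Consider first the case $w=u$. If $w'=u$, then $S$ has cube zero. So $w'\in Z$, and we put $o=w'$. If $ab=u$ with $a,b\in A$, then choosing $c\in A$ with $bc\in Z$ gives $o=uc=a(bc)=u$, a contradiction. So $AA\subseteq Z$, and (II) holds.

In the remaining case $w\in Z$, and we put $o=w$. Let
\[
H=\{(a,b)\in A\times A:ab=u\},\qquad B=\{c\in A:uc\neq o\}.
\]
Since $A$ generates $u$, the set $H$ is not empty. Since $S$ does not have cube zero, $B$ is not empty. If $(a,b)\in H$ and $c\in B$, then $a(bc)=uc\neq o$, so
\begin{equation}\label{H}
(b,c)\in H\qquad\text{and}\qquad au=uc.
\end{equation}
Thus $v=uc$ does not depend on $c\in B$. Applying~\eqref{H} again, with $(b,c)$ in place of $(a,b)$, gives $B\times B\subseteq H$. In particular $cu=v$ for $c\in B$.

Conversely, let $(a,b)\in H$ and $c\in B$. Then $(ca)b=cu\neq o$, so $(c,a)\in H$ and $b\in B$. The same argument, applied to $(c,a)$, gives $a\in B$. Hence $H=B\times B$.

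Finally, $v=c^3\in P\cup\{c\}$ for $c\in B$. If $c^3=c$, then $cd=c(c(cd))=o$ whenever $cd\in Z$, contrary to~\eqref{rich}. So $v\in P\setminus\{o\}$, and (III) holds.

It remains to consider automorphisms. A rich row contains at least three elements of $Z$, since it is not the union of two dull sets. In each of (I)--(III), an element $s\notin A$ either is an identity or has $|sS|\leq2$, while $aS\subseteq Z\cup\{u,a\}$ for $a\in A$. So $A=\{s:2<|sS|<n\}$ is invariant under $\Aut S$.

The set $Z$ is uniform, but $Z\cup\{u\}$ is not. For $e=1$ this follows from the maximality of $Z$. In case (I) it follows from the rule for multiplying by $u$, as $S$ does not have cube zero. By~\eqref{union}, every automorphism preserves $Z$, and so fixes $u$. In case (III) it also fixes $o$, since $ZA=\{o\}$. Therefore a non-trivial automorphism gives a non-trivial symmetry of $M$, and is determined by that symmetry.

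Apart from $M$, the data in (I)--(III) can be chosen in $\exp(O(n))$ ways. Also $|A|^2\log|Z|\leq F(n-1)$. By Lemma~\ref{rigid}, the semigroups above that have a non-trivial automorphism form a negligible set.
\end{proof}

\begin{Thm}\label{exceptions}
The number of semigroups on $[n]$ that do not have cube zero is $(1+o(1))\,n^2h(n-1)$. The number that are not nilpotent is $(2+o(1))\,n\ell\,h(n-1)$. In each case, dividing by $n!$ gives the asymptotic number of isomorphism classes.
\end{Thm}
\begin{proof}
We bound weights from above and numbers of tables from below.

For the upper bounds it suffices to count the tables in Theorem~\ref{structure}. Fix $u$, $A$, $Z$ and $o$, and write $r=|A|$ and $t=|Z|$, so that there are $t^{r^2}$ frames with these data. Cases (I) and (II) give at most $9t^{r^2}$ tables. In case (III), the table is determined by right multiplication by the elements of $A$. So there are at most $\binom{r}{k}t^{r^2-k^2}$ tables with $|B|=k$ for each of the $t$ choices of $v$, and only the choice $v=u$ can give a semigroup that is not nilpotent. Now
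\begin{equation}\label{largeB}
\sum_{k\geq2}\binom{r}{k}t^{1-k^2}\leq\sum_{k\geq2}(n/t^{3/2})^k=o(1).
\end{equation}
Hence there are at most $(r+9+o(1))t^{r^2}$ tables, of which at most $(r/t+9+o(1))t^{r^2}$ are not nilpotent. Summing over $u$, $A$, $Z$ and $o$, and applying~\eqref{averages} with $n-1$ in place of $n$, gives both upper bounds.

For the lower bounds, choose $u$, $A$, $Z$ and $o$ with $t$ moderate, and choose $y\in A$ and $v\in(Z\cup\{u\})\setminus\{o\}$. Choose the products $ab\in Z$ for the $r^2-1$ pairs $(a,b)\neq(y,y)$ in $A\times A$, in such a way that every element of $Z$ occurs. As in Lemma~\ref{rigid}, there are $(1-o(1))t^{r^2-1}$ ways to do this. Put $y^2=u$ and $uy=yu=v$, put $u^2=u$ if $v=u$, and let all remaining products be $o$.

This multiplication is associative. If $v\in Z$, then $y^3=v$ and every other triple product is $o$, however it is bracketed. If $v=u$, then a triple product is $u$ when all its factors lie in $\{y,u\}$, and is $o$ otherwise. The semigroup does not have cube zero, and it is not nilpotent when $v=u$.

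Our choices can be recovered from the table: $o$ is the zero, $A=S\setminus S^2$, and $y$ is the only element of $A$ with $y^3\neq o$. So for each $u$, $A$, $Z$ and $o$ we obtain $(1-o(1))\,rt^{r^2}$ tables, of which $(1-o(1))(r/t)t^{r^2}$ are not nilpotent. The lower bounds follow from~\eqref{averages}.
\end{proof}

The proof shows that almost all of the exceptions are themselves nilpotent, with $|S^3|=2$ and $|S^4|=1$.

\begin{Thm}\label{main}
The number of semigroups on $[n]$ is asymptotic to $h(n)$, and $f(n)\sim h(n)/n!$. Whether we count tables or isomorphism classes, the proportion of semigroups of order $n$ that do not have cube zero is
\[
\exp\bigl(-2n(\log n-\log\log n)+O(n)\bigr).
\]
\end{Thm}
\begin{proof}
By Lemma~\ref{calculus}(iii), $n^2h(n-1)/h(n)=\exp(-2n\lambda+O(n))$. Now combine Theorems~\ref{cube} and~\ref{exceptions}.
\end{proof}

Since $h(n-1)/n!\sim f(n-1)/n$, Theorem~\ref{exceptions} takes the form given in the introduction. The statement about proportions remains true if anti-isomorphic semigroups are identified, since this changes each count by a factor of at most two.

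\begin{Thm}\label{monoids}
The number of monoids on $[n]$ is asymptotic to $nh(n-1)$, and the number of their isomorphism classes is asymptotic to $f(n-1)$. In either sense, almost all monoids are obtained by adjoining an identity to a semigroup of cube zero.
\end{Thm}
\begin{proof}
A non-trivial monoid does not have cube zero. In cases (II) and (III) of Theorem~\ref{structure} we have $S^2\neq S$, and in case (I) the only possible identity element is $u$. So, apart from a negligible set, every monoid has the stated form. Theorem~\ref{cube} counts the monoids of this form.
\end{proof}

\section{Finite commutative semigroups and semirings}
\label{sec:comm}

In the commutative case we use frames in which $M$ is symmetric. Define
\[
h_c(n)=\sum_{t=1}^n\binom{n}{t}t^{\binom{n-t+1}{2}+1},\qquad
F_c(n)=\max_{1\leq t\leq n}\binom{n-t+1}{2}\log t,
\]
and let $f_c(n)$ be the number of isomorphism classes of commutative semigroups of order $n$.

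\begin{Thm}\label{commutative}
Theorems~\textup{\ref{cube}}, \textup{\ref{exceptions}}, \textup{\ref{main}} and~\textup{\ref{monoids}} hold for commutative semigroups, with $h_c$ and $f_c$ in place of $h$ and $f$, except that the proportion in Theorem~\textup{\ref{main}} is $\exp\bigl(-n(\log n-\log\log n)+O(n)\bigr)$.
\end{Thm}
\begin{proof}
We regard a cell as an unordered pair, with repetition allowed. So $r$ elements give $\binom{r+1}{2}$ cells, and each generator has one line. We define negligibility using $F_c$. The algebraic arguments apply as they stand, and the counting arguments change as follows.

Since $\binom{r+1}{2}=\frac12r^2+\frac12r$, the main terms in Lemma~\ref{calculus}(i) and~(ii) are halved, with an error of $O(n\ell)$. So~\eqref{averages} still holds, and the maximum defining $F_c(n)$ is attained at a moderate $t$. For moderate $t$ we have $(n-t)\log t=n\lambda+O(n)$. Hence
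\begin{equation}\label{Fc}
F_c(n)=\tfrac12F(n)+\tfrac12n\lambda+O(n),\qquad F_c(n)-F_c(n-1)=n\lambda+O(n).
\end{equation}

In Lemma~\ref{rigid}, a permutation that moves $i$ points moves at least $i(r-1)/2$ cells, which is enough for the same conclusion. In Lemmas~\ref{notmoderate} and~\ref{nonstandard}, the number of cells is halved up to $O(n)$, and only one of $xz$ and $zx$ need be chosen. In Theorem~\ref{count}, each repeat allows us to skip $|X|$ cells, and $|X|\log t\geq n/8$ still dominates $O(\ell)$. So that theorem holds with $F_c$ in place of $F$.

We have $F_c(n-e)\leq F_c(n-1)-\frac12(e-1)n\ell$ for $1\leq e\leq20n/\ell$, so the case $e\geq2$ is negligible. When $e=1$, we again need only $k=n/10$ in Theorem~\ref{count}(ii). When $e=0$, it now suffices to take $k=1.05n$, by~\eqref{Fc}. This many cells are supplied by $21$ lines that are not rich. They are also supplied by the $|A|$ cells $\{u,b\}$ in the proof of Theorem~\ref{structure}, together with one further line that is not rich. So Theorem~\ref{structure} holds.

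Finally, the sum~\eqref{largeB} becomes
\[
\sum_{k\geq2}\binom{r}{k}t^{1-\binom{k+1}{2}}=O(\ell^2).
\]
This is $o(r)$, and after division by $t$ it is $o(1)$. So the upper bounds in Theorem~\ref{exceptions} keep their form. The semigroups constructed for the lower bounds are commutative when the products on $A\times A$ are chosen symmetrically.
\end{proof}

A \emph{semiring} is a set with a commutative associative addition, and an associative multiplication that distributes over addition on both sides. We do not require a neutral element for either operation.

\begin{Thm}\label{semirings}
The number of semirings on $[n]$ is $\exp\bigl(\frac32F(n)+\frac12n\lambda+O(n)\bigr)$. Whether we count tables or isomorphism classes, in all but a proportion at most $\exp(-n\lambda+O(n))$ of them the additive and multiplicative semigroups both have cube zero.
\end{Thm}
\begin{proof}
Fix $A$, $Z$ and $o$, where $|Z|$ attains the maximum defining $F(n)$. Define multiplication by any frame with these data, and addition by any symmetric frame with these data. Both sides of each distributive law equal $o$, so we obtain a semiring. By~\eqref{Fc}, this gives at least $\exp(F(n)+F_c(n)-O(n))$ semirings. Theorems~\ref{main} and~\ref{commutative} give a matching upper bound.

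The automorphism group of a semiring is contained in that of each of its two semigroups. By Theorems~\ref{exceptions} and~\ref{commutative}, the semirings in which one of these semigroups does not have cube zero have weight at most
\[
\exp\bigl(F(n-1)+F_c(n)+O(n)\bigr)+\exp\bigl(F(n)+F_c(n-1)+O(n)\bigr).
\]
By Lemma~\ref{calculus}(iii) and~\eqref{Fc}, this is $\exp(F(n)+F_c(n)-n\lambda+O(n))$. The theorem follows.
\end{proof}

\end{document}
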